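\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\title{Absence of Absolutely Continuous Spectrum\\
for Random Schr\"odinger Operators\\ in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The continuum Anderson model in the plane, with bounded independent couplings on the unit
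squares, is shown to have almost surely no absolutely continuous spectrum. There is no
restriction on the energy or on the strength of the disorder. We also prove that the
Kubo--Greenwood conductivity is bounded at every energy above the bottom of the spectrum.
Both results follow from an inequality which compares the scattering matrix of the random
medium with the Dirichlet form of the square lattice. The single-site perturbations have
infinite rank. This difficulty is overcome by bound states in the continuum, which serve
as channels of rank one, and by an estimate showing that narrow resonances are rarely
degenerate.
\end{abstract}

\section{Introduction}

The subject of this paper is the random Schr\"odinger operator
\begin{equation}\label{H}
H(\omega)=-\Delta+\sum_{j\in\Z^2}\alpha_j(\omega)\chi_j
\end{equation}
in $L^2(\R^2)$. Here $\chi_j$ is the characteristic function of the unit square $C_j$
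centred at $j$, which we call a cell. The couplings $\alpha_j$ are i.i.d. Their density
$\varphi$ has compact support and is H\"older continuous apart from finitely many jumps.
The basic example is the uniform distribution on an arbitrarily short interval.

On the line, Kostrykin and Schrader \cite{KS} studied such operators through the
scattering matrices of finite pieces of the potential. The transmission amplitude decays
at the rate given by the Lyapunov exponent, this rate is positive off a discrete set, and
so there is no absolutely continuous spectrum (see also \cite{DSS}). They proposed to
carry the scattering approach over to higher dimensions, and did so for the density of
states in \cite{KS2}.

Scaling theory \cite{AALR} predicts that in the plane, too, any amount of disorder
destroys the absolutely continuous spectrum; see \cite[Problem 2]{Si}. For (\ref{H}) this
is known near the edges of the spectrum and in regimes of large disorder, where one has
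localization \cite{HM,CH,BK,AENSS}. The energy intervals covered by these results shrink
to a point as the disorder becomes weak. For the lattice $\Z^2$ with uniformly distributed
potential, pure point spectrum at all energies was recently announced in \cite{OAI}. That
argument closes scattering channels one at a time by varying single values of the
potential, which on the lattice are perturbations of rank one.

Our main result (Theorem \ref{main}) is that \emph{almost surely the operator (\ref{H})
has no absolutely continuous spectrum}. We do not decide whether it has singular
continuous spectrum. We also prove (Corollary \ref{kubo}) that for every $E$ above the
bottom of the spectrum
\begin{equation}\label{cond}
\sup_{0<\eta\le1}\ \eta^2\sum_{j\in\Z^2}|j|^2\,
\E\|\chi_j(H-E-i\eta)^{-1}\chi_0\|_2^2<\infty ,
\end{equation}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. This is the diffusive upper bound on the
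conductivity. For the free operator the expression grows like $\eta^{-1}$.

The plan of the proof is as follows. An absorbing term added to $H$ defines a scattering
channel, in the manner of B\"uttiker's voltage probes \cite{Bu}. The transmission
coefficients between the channels define a Dirichlet form $\cQ$. When the absorption is
strong, $\cQ$ is dominated by the Dirichlet form of $\Z^2$. We remove the absorption in
steps which hardly increase $\E\cQ$. Recurrence of $\Z^2$ then shows that no flux reaches
infinity. The form $\cQ$, the closing of channels by Cauchy distributed real shifts, and
the use of increasingly rare resonant configurations as ``ports'' are ideas of
\cite{OAI}. We use no result of that paper.

Three further ingredients are needed in the continuum. The first is an inequality, valid
for perturbations of any rank, which says that $\cQ$ is a superharmonic function of a
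complex coupling, up to an error governed by the \emph{second} singular value of the local
resolvent (Section 3).

The second is a proof that this singular value is rarely large (Section 4). Some input of
this kind is to be expected, since for systems with Kramers degeneracy the conductivity is
predicted to diverge \cite{HLN}. The estimate is of the type introduced by Minami
\cite{Mi}. As in the work of Dietlein and Elgart \cite{DE}, which treats low energies, we
apply Cartan's lemma to a discriminant. To bound the discriminant from below at all
energies, we follow the zero set of a determinant to a separable complex potential.

The third is a supply of ports (Sections 5 and 6). They are made from bound states in the
continuum of a separable potential, a classical device \cite{Ro}. Unique continuation and
analyticity in the couplings show that such ports detect every wave in the medium. The
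proof is completed in Section 7.

\section{Auxiliary Results}

Adding a constant to $H$, we assume that the support of $\varphi$ begins at $0$. We fix
$E>0$ and an open interval $J\subset(0,E)$ on which $\varphi$ has a positive lower bound.
For some $\nu\in(0,1]$ we have $\|\varphi(\cdot+h)-\varphi\|_{L^1}\le C|h|^\nu$. Constants
may depend on $E$ and $\varphi$.

We use a large integer $R$ and put $\ell=R^{C_0}$, where $C_0$ will be fixed in Section 5.
All statements are meant for sufficiently large $R$. The exponents in bounds $R^C$ may
depend on $C_0$. The exponents in Section 4 and in the first term of Lemma
\ref{wegner}(iii) do not. The letter $K$ denotes any quantity of the form
$\exp(\log^CR)$.

Until the end of Section 7 we work on a torus whose side is much larger than all other
lengths. Sets $S$ are unions of cells of diameter at most $3\ell^6$. We write $|S|$ for
the number of cells, $\chi_S$ for the characteristic function, $\|u\|_S$ for the norm in
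$L^2(S)$, and $S^{(k)}$ for $S$ together with $k$ surrounding layers of cells. The square
$C_x^{(r)}$ is denoted by $B(x,r)$. The pairing $\langle u,w\rangle=\int uw$ is bilinear,
and $s_1\ge s_2\ge\dots$ are singular values.

We consider the operators
\[
L=-\Delta+V-E-i\Gamma,\qquad G=L^{-1},\qquad G_S=\chi_SG\chi_S .
\]
The functions $V$ and $\Gamma$ are real, bounded by a fixed constant, and constant on
cells, and $\Gamma\ge\eta\ge e^{-2\ell}$. Then $G$ is Hilbert--Schmidt, $G^T=G$,
$\|G\|\le1/\eta$, and
\begin{equation}\label{ward}
\Im G=G\Gamma G^*=G^*\Gamma G .
\end{equation}
In particular $\|\Gamma^{1/2}G\Gamma^{1/2}\|\le1$.

\begin{lemma}\label{rank}
Let $1/a$ be a large integer, $n=a^{-2}|S^{(k)}|$ and $\|X\|\le1$. Then
\begin{equation}\label{rank1}
s_{n+1}(\chi_SGX)\le Ca+(Ca)^k\|\chi_{S^{(k)}}GX\| .
\end{equation}
If $\Gamma\ge\tau$ on $S$, then
\begin{equation}\label{cap}
\tau\|\chi_SG\Gamma^{1/2}\|_2^2\le R^C .
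\end{equation}
\end{lemma}

\begin{proof}
Require that $u=GXf$ have mean zero on each of the $n$ squares of side $a$ which tile
$S^{(k)}$. The Poincar\'e and Caccioppoli inequalities give
$\|u\|_{S^{(i)}}\le Ca(\|u\|_{S^{(i+1)}}+\|f\|)$ for $i<k$. Iteration proves
(\ref{rank1}). The $n$-th singular value of $\tau^{1/2}\chi_SG\Gamma^{1/2}$ is at most
$1$. It is at most $R^Cn^{-1/2}$ by (\ref{rank1}) with $k=\ell^2$, and at most
$R^C/(\eta n)$ by elliptic regularity. Hence the sum of the squares is at most
$R^C\ell$.
\end{proof}

Next we record the Wegner estimates that we need. They hold conditionally on all the
variables which are not mentioned.

\begin{lemma}\label{wegner}
Let $T\ge1$.

(i) If $s\chi_S$ is added to $V$, then the set of $s$ in a fixed bounded interval for
which $\|G_S\|>T$ has measure at most $R^C/T$.

(ii) If each coupling in $S$ has, given the others, a density bounded by $\rho\ge1$, then
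$\P\{\|G_S\|>T\}\le R^C\rho/T$ and $\E\|G_S\|\le R^C\rho$.

(iii) If $k\ge2$ and the couplings in $S^{(k)}$ are independent with bounded densities,
then $\P\{\|G_S\|>T\}\le(k|S|)^C/T+R^Ce^{-k}$.
\end{lemma}

\begin{proof}
(i) Let $A(s)$ be the shifted $G_S$, so that $A(s)=A(0)-sA(0)A(s)=A(0)-sA(s)A(0)$. By
(\ref{rank1}) there is an orthogonal projection $\Pi$ of rank $n\le R^C$ for which
$(1-\Pi)A(0)$ and $A(0)(1-\Pi)$ are smaller than a prescribed constant. Hence
$\|A(s)\|\le2\|\Pi A(s)\Pi\|+1$. For a unit vector $f$, the function
$\langle\bar f,A(s)f\rangle$ is the Cauchy transform of a measure of mass at most one.
Polarization and the weak $L^1$ inequality give the bound $Cn^3/T$.

(ii), (iii) Increase $\Gamma$ by $\chi_S/T$ and call the new inverse $G'$. If
$\|G_S\|>T$, then $\|G'_S\|\ge T/2$ by the resolvent identity, and
$\|\Im G'_S\|\ge T/4$ by (\ref{ward}). Since $\Im G'_S\ge0$, some cell of $S$ has
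$\|G'_{C_j}\|\ge T/(4|S|)$. Now (i) for this cell and $\|G\|\le e^{2\ell}$ give (ii). For
(iii), consider the event that $\|G'_{B(j,k)}\|\le e^k$ for some value of $\alpha_j$. It
does not depend on $\alpha_j$, and by (ii) it fails with probability at most $R^Ce^{-k}$.
On this event (\ref{rank1}) allows $n\le Ck^2$ in the proof of (i).
\end{proof}

\begin{lemma}\label{det}
Let $A$ be an operator in $L^2(S)$ with $\|A\|\le Z$ and $s_{n+1}(A)\le\epsilon$, where
$\epsilon\le1\le Z$. Put $Z_1=(CZ/\epsilon)^{Cn}$. There is an analytic function $d(t)$
of $t\in L^\infty(S)$, $\|t\|_\infty\le1/(2\epsilon)$, whose zeros are, with multiplicity,
the points where $1+At$ is not invertible, and
\[
|d|+\|d\,(1+At)^{-1}\|\le Z_1,\qquad |d|\ge(C\|(1+At)^{-1}\|)^{-n}.
\]
If two singular values of $1+At$ are at most $\epsilon'$, then
$|d|+|\nabla d|\le Z_1\epsilon'$.
\end{lemma}

\begin{proof}
Write $A=A_1+A_2$, where $A_1$ has rank $n$ and $\|A_2\|\le\epsilon$. Then
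$1+At=(1+A_2t)(1+F)$ with $F=(1+A_2t)^{-1}A_1t$ of rank at most $n$. Put $d=\det(1+F)$.
The bounds follow on expressing the determinant and the adjugate of $1+F$ through its
singular values.
\end{proof}

Finally we recall the three-circle inequality. If $(-\Delta+W)\psi=f$ in a disc
$\mathbb D_{2r}$ with $r\ge1$, where $W$ is bounded and complex valued, and if
$\mathbb D'\subset\mathbb D_r$ is a disc of radius $r/100$, then
\begin{equation}\label{three}
\|\psi\|_{\mathbb D_r}\le e^{Cr^{4/3}}
(\|\psi\|_{\mathbb D'}+\|f\|_{\mathbb D_{2r}})^\vartheta
(\|\psi\|_{\mathbb D_{2r}}+\|f\|_{\mathbb D_{2r}})^{1-\vartheta}.
\end{equation}
Here $\vartheta>0$ is an absolute constant and $C$ depends on $\|W\|_\infty$. This is the
standard consequence of the Carleman estimate used in \cite{BK}.

\section{The Dirichlet Form of the Scattering Matrix}

A \emph{channel} $a$ consists of a function $\Gamma_a\ge0$, constant on cells, and a label
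$x_a\in\Z^2$ within distance $2R$ of every cell of its support. We suppose that
$\Gamma=\sum_a\Gamma_a$. For a real function $\theta$ on the lattice put
$\theta_a=\theta(x_a)$ and
\[
\cQ=\frac12\sum_{a,b}(\theta_a-\theta_b)^2\tr(\Gamma_aG\Gamma_bG^*),\qquad
M_x(S)=\sum_a(\theta_a-\theta_x)^2\|\chi_SG\Gamma_a^{1/2}\|_2^2 .
\]
A channel $\tau\chi_S$ with label $x$ contributes the row sum $\tau M_x(S)$ to $2\cQ$.
Splitting a channel into two with the same label changes nothing. Define
$Y:\bigoplus_aL^2\to L^2$ by $Y(f_a)=\sum_a\Gamma_a^{1/2}f_a$. By (\ref{ward}) the
scattering matrix $\mathsf S=1+2iY^*GY$ is unitary, and $8\cQ$ is the squared
Hilbert--Schmidt norm of its commutator with $\theta$.

\begin{lemma}\label{super}
Add $z\chi_S$ to $L$, where $z=t-i\lambda$, $\lambda\ge0$, and regard $\lambda\chi_S$ as a
channel with label $x$. Then, as a function of $(t,\lambda)$,
\[
|\nabla\cQ|\le M_x(S),\qquad \Delta\cQ\le8\,s_2(G_S)\,M_x(S).
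\]
\end{lemma}

\begin{proof}
Let $\Theta$ be multiplication by $\theta_a-\theta_x$, and let
$\Gamma^{[k]}=Y\Theta^kY^*$. For $k=1,2$ these functions do not depend on $z$, and
\[
\cQ=\tr(\Gamma^{[2]}\Im G)-\tr(\Gamma^{[1]}G\Gamma^{[1]}G^*).
\]
Put $X=Y^*G\chi_S$, so that $\|\Theta X\|_2^2=M_x(S)$ and $X^*X=\Im G_S$. From
$\partial_zG=-G\chi_SG$ we obtain
\[
\partial_z\cQ=\tfrac i2\tr(\Theta XX^T\Theta\,\mathsf S^*),\qquad
\partial_z\partial_{\bar z}\cQ=-\tr(\beta\bar\beta),\qquad \beta=X^*\Theta X .
\]
The first formula gives the first claim. Write $\beta=\beta_1+i\beta_2$ with $\beta_1$
real symmetric and $\beta_2$ real antisymmetric. Then
$-\tr(\beta\bar\beta)=\|\beta_2\|_2^2-\|\beta_1\|_2^2$. The operator $\Im G_S$ is real. Let
$\Pi$ project onto the complement of a real eigenvector for its largest eigenvalue. By the
min-max principle $\|X\Pi\|^2\le s_2(G_S)$. By antisymmetry,
$\|\beta_2\|_2^2\le2\|\beta\Pi\|_2^2\le2M_x(S)\|X\Pi\|^2$.
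\end{proof}

We shall often change the operator inside a square or a diamond $B$. Let $\partial B$ be
the outermost layer of cells of $B$. Choose a smooth cutoff $\zeta$ which equals one on
$B\setminus\partial B$, vanishes outside $B$, and varies only in the middle half of the
layer. (For a single cell take $\zeta=0$.) If $L$ and $L'$ agree outside $B$, $f=0$ on $B$
and $u=Gf$, then
\begin{equation}\label{ring}
G'f=(1-\zeta)u-G'\xi,\qquad \operatorname{supp}\xi\subset\partial B,\qquad
\|\xi\|\le C\|u\|_{\partial B}.
\end{equation}
Indeed, $\xi=[\Delta,\zeta]u+(L'-L)(1-\zeta)u$.

Let $B$ be a square with centre $x$. Define a reference system by putting $V=E$ on $B$,
restricting all channels to the complement $B^c$, and adding the channel $\chi_B$ with
label $x$. Denote its inverse and its form by $G^B$ and $\cQ^B$. By (\ref{ward}) and
(\ref{ring}), the functions $u=Gf$ and $u^B=G^Bf$ satisfy
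\begin{equation}\label{ring2}
\begin{gathered}
\|u^B\|_B\le C\|u\|_{\partial B},\qquad \|u\|_B\le C(1+\|G_B\|)\|u^B\|_B,\\
\|\Gamma^{1/2}u\|_B^2\le CZ\|u^B\|_B^2,\qquad\text{where } Z=1+\|G_{\partial B}\| .
\end{gathered}
\end{equation}
We put
\[
\cD=\sum_{|i-j|=1}(\theta_i-\theta_j)^2,\qquad
\cD_x=\sum_{|i-j|=1}e^{-|i-x|/\ell^6}(\theta_i-\theta_j)^2,
\]
\[
\cV(B)=\cD_x+\sum_a(\theta_a-\theta_x)^2\|\chi_BG^B\chi_{B^c}\Gamma_a^{1/2}\|_2^2 .
\]
The quantities $\cV(B)$ and $\cQ^B$ do not depend on anything inside $B$. The squared
oscillation of $\theta$ within distance $3\ell^6$ of $x$ is at most $R^C\cD_x$. Thus, by
(\ref{cap}), the nearby channels contribute at most $R^C\cD_x$ to $\cV(B)$, and to
$\tau M_x(S)$ if $\Gamma\ge\tau$ on $S$. For the same reason, replacing $\theta_x$ by a
nearby value costs at most a factor two and an additive term $R^C\cD_x$. We use these two
facts without further comment.

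\begin{lemma}\label{box}
(a) If $S\subset B$, $\Gamma\ge\tau$ on $S$, and $y$ is within distance $2R$ of $B$, then
$\tau M_y(S)\le R^CZ\cV(B)$.

Suppose that each coupling in $\partial B$ has a conditional density bounded by
$\rho\ge1$, and let $\E_\partial$ be the average over these couplings. Then

(b) $\E_\partial\cV(B')\le R^C\rho\,\cV(B)$ for every square
$B'\subset B\setminus\partial B$;

(c) $\cV(B)\le R^C\rho^2\sum_{C_y\subset\partial B}\E_\partial\cV(C_y)$;

(d) $\E_\partial|\cQ-\cQ^B|\le R^C\rho\,\cV(B)$.
\end{lemma}

\begin{proof}
Summing the last inequality of (\ref{ring2}) over an orthonormal basis in each channel
gives (a). For (b), apply (a) to the reference system of $B'$ and use Lemma
\ref{wegner}(ii). The first inequality of (\ref{ring2}) for $B$ and the second for the
cells of $\partial B$ give $\cV(B)\le R^CZ^2\sum_y\cV(C_y)$. Since $Z\le R^C\rho$ with
probability at least $1/2$, (c) follows.

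For (d), first add the channel $\lambda\chi_B$ and increase $\lambda$ from $0$ to $1$. By
Lemma \ref{super} and (a),
$\E_\partial|\partial_\lambda\cQ|\le R^C\rho\,\cV(B)/(\lambda+\eta)$. Then move $V$ to $E$
and switch off the other channels in $B$, cell by cell. During this second stage $Z\le2$,
and each derivative is at most $R^C\cV(B)$.
\end{proof}

\section{Simplicity of Narrow Resonances}

By Lemma \ref{wegner}, the first singular value of $G_{C_y}$ exceeds $T$ with probability
at most $R^C/T$. In this section we show that for the second singular value the
probability is much smaller. Throughout, $N$ is an integer with $N\ge\log^2R$ and
$N^3<\ell$.

We begin with a model operator. Let $S_k$ be the rectangle centred at $y$ with sides
$a=2k+1$ and $b=4k+1$. Taking $y$ as the origin, put
$W=\mathbf 1_{|x_1|>a/2}+\mathbf 1_{|x_2|>b/2}$.

\begin{lemma}\label{model}
Let $N\le k\le N^3$. In the disc $|\lambda|\le\log^3N$ the spectrum of
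$-\Delta-i\sqrt N\,W$ in $L^2(\R^2)$ consists of algebraically simple eigenvalues at
mutual distances at least $N^{-C}$. In this disc the resolvent is bounded by
$N^C(1+1/\operatorname{dist}(\lambda,\mathrm{spectrum}))$.
\end{lemma}

\begin{proof}
The operator is the tensor sum of $h_a$ and $h_b$, where
$h_a=-d^2/dx^2-i\sqrt N\,\mathbf 1_{|x|>a/2}$. Put $\varsigma=e^{i\pi/4}N^{-1/4}$. Matching
solutions at $\pm a/2$ shows that the eigenvalues $\lambda_m$ of $h_a$ in
$|\lambda|\le\log^4N$ are simple and solve
\[
F(\lambda):=\big(a\sqrt\lambda+2\arcsin(\varsigma\sqrt\lambda)\big)^2=\pi^2m^2,
\qquad m=1,2,\dots
\]
The explicit Green function gives the stated resolvent bound for $h_a$ in that disc. There
$F'=a^2(1+(4+o(1))\varsigma/a)$ uniformly. So for $m\ne m'$ the difference
$\lambda_m-\lambda_{m'}$ has modulus at least $a^{-2}$, and its argument is
$-(4+o(1))\Im\varsigma/a$ modulo $\pi$. For the eigenvalues $\mu_n$ of $h_b$ the argument
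is about half as large. Therefore the sums $\lambda_m+\mu_n$ are $N^{-C}$-separated.

Both numerical ranges lie in the fourth quadrant. For large negative $z$, the resolvent of
the sum is the integral of $(2\pi i)^{-1}(h_a-\lambda)^{-1}\otimes(h_b-z+\lambda)^{-1}$
over the suitably oriented line $\Re(e^{i\pi/4}\lambda)=-1$. Move the line to a level near
$2\log^3N$ at distance at least $N^{-C}$ from the eigenvalues. The new integral is
analytic and $O(N^C)$ for $|z|\le\log^3N$. The residues are
$\Pi_m\otimes(h_b-z+\lambda_m)^{-1}$, where the Riesz projections $\Pi_m$ have rank one and
norm $O(N^C)$. This proves the lemma.
\end{proof}

\begin{theorem}\label{minami}
There is an integer $C_1\ge10$ with the following property. Suppose that the couplings in
$B(y,N^3)$ are independent with bounded densities, and that $\Gamma\le N^{-C_1}$ there.
Let the other couplings be arbitrary. Then for $T\ge\exp(N^{C_1})$
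\[
\P\{s_2(G_{C_y})>T\}\le e^{-4N}/T .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: a reference configuration.} Let $\mathcal G_i$ be the event that
$\|G_{S_{(i+1)N}}\|\le N^C$ for some choice of the couplings in $S_{iN}$. It depends only
on the couplings outside $S_{iN}$. By Lemma \ref{wegner}(iii) with $k=N$, its probability
given the couplings outside $S_{(i+2)N}$ is at least $1/2$. Hence the events
$\mathcal G_2,\mathcal G_4,\dots,\mathcal G_{20N}$ all fail with probability at most
$2^{-10N}$. They do not depend on $\alpha_y$, so this case contributes at most
$2^{-10N}R^C/T\le e^{-5N}/T$.

Now fix $i$, and put $\Lambda=S_{iN}$ and $\Lambda^*=S_{iN+\lfloor N/2\rfloor}$. Freeze the
couplings outside $\Lambda^*$, and identify the vector $\alpha$ of the others with a step
function. Its density is at most $e^{N^C}$. We show that every $\alpha^0\in\mathcal G_i$ is
the centre of a cube $\mathcal U$ of side $\varrho=N^{-C}$ such that
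\begin{equation}\label{local}
\big|\{\alpha\in\mathcal U:\ s_2(G_{C_y})>T\}\big|\le e^{N^C}\,T^{-1-N^{-C}}.
\end{equation}
Since $e^{N^C}$ such cubes cover $\mathcal G_i$, this proves the theorem for large $C_1$.

\emph{Step 2: reduction to a discriminant.} Let $\alpha^r$ agree with $\alpha^0$ outside
$\Lambda$ and realize $\mathcal G_i$, and let $G^r$ be the corresponding inverse. Put
\[
A=\Re G^r_{\Lambda^*},\qquad t=\alpha-\alpha^r,\qquad \cK(\alpha)=1+At .
\]
The operator $A$ is real symmetric and $\|A\|\le N^C$. By (\ref{rank1}), Lemma \ref{det}
applies with $\epsilon=1/(2N)$ and $n=N^C$. Let $d(\alpha)$ be the resulting function.
Suppose that $\cK\psi=Af$, that is, $\psi=A(f-t\psi)$. Then
\begin{equation}\label{pass}
\int(\Im t)|\psi|^2=\Im\int f\bar\psi,\qquad \|\psi\|\le N^C(\|\psi\|_S+\|f\|),
\end{equation}
where the inequality holds if $|t|\le N$ on $S$ and $|t|\le1/(2\|A\|)$ off $S$.

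Consider the line $\alpha+s\chi_\Lambda$ for real $\alpha$ near $\alpha^0$. The compression
of $\cK^{-1}A$ to $\Lambda$ is a self-adjoint pseudo-resolvent in $-s$. So the zeros of $d$
on this line are real. By (\ref{pass}) and symmetry, $\|\cK^{-1}\|\le N^C$ at distance
$N^{-C}$ from them. By Lemma \ref{det} and Jensen's formula there are at most $N^C$ zeros
in $|s|\le2$. Hence we can choose a circle $|s|=r_0$, $1/2\le r_0\le1$, and a number
$\varrho=N^{-C}$, such that $|d|\ge e^{-N^C}$ on the circle for all complex $\alpha$ with
$\|\alpha-\alpha^0\|_\infty\le100\varrho$. Inside the circle, $d$ is a monic polynomial in
$s$ times a factor of modulus between $e^{-N^C}$ and $e^{N^C}$. Let $\mathsf D(\alpha)$ be
the discriminant of this polynomial. It is analytic, bounded by $e^{N^C}$, and constant in
the direction $\chi_\Lambda$. We claim that
\begin{equation}\label{disc}
\sup_{\mathcal U}|\mathsf D|\ge e^{-N^C}.
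\end{equation}

Let us first deduce (\ref{local}). If $s_2(G_{C_y})>T$, there is a two-dimensional space of
functions $\psi=Gf$, with $f$ supported in $C_y$, on which
$\|f\|\le\|\psi\|_{\Lambda^*}/T$. Normalize $\|\psi\|_{\Lambda^*}=1$. From
$\psi=G^r(f-t\psi)$ we get
$\langle t\bar\psi,(\Im G^r)t\psi\rangle\le N^C/T$. Since $0\le\Im G^r_{\Lambda^*}\le N^C$,
it follows that $\|\cK\psi\|\le N^CT^{-1/2}$. By Lemma \ref{det}, $d$ and $\partial_sd$ are
then at most $e^{N^C}T^{-1/2}$, and so is $\mathsf D$. Apply Cartan's lemma \cite{Le} along
the segments issuing from a point where (\ref{disc}) is attained. It shows that this bound
on $\mathsf D$ holds only on a subset of the doubled cube of measure
$e^{N^C}T^{-N^{-C}}$. This subset consists of segments parallel to $\chi_\Lambda$. Lemma
\ref{wegner}(i) on each of them gives (\ref{local}), because $R^C\le e^N$.

\emph{Step 3: a curve with small slope.} To prove (\ref{disc}), suppose that
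$|\mathsf D|\le e^{-\mathsf L}$ on $\mathcal U$. Then for every $\alpha\in\mathcal U$ some
zero $s\in[-1,1]$ has $|\partial_sd|\le\exp(N^C-\mathsf LN^{-C})$. At a real zero choose a
real $\psi\ne0$ in the kernel of $\cK$. Then $t\psi$ lies in the kernel of $\cK^T$. So
$\nabla d$ is a multiple of the vector $(\|\psi\|_{C_j}^2)_j$, and at almost every point of
the real zero set this vector is the normal. By (\ref{pass}),
$\|\psi\|\le N^C\|\psi\|_\Lambda$. Hence every segment $\alpha+[-1,1]\chi_\Lambda$,
$\alpha\in\mathcal U$, meets the set
\[
\mathcal Z=\{d=0,\ |\nabla d|\le\varepsilon\}\cap(\mathcal U+[-1,1]\chi_\Lambda),
\qquad \varepsilon=\exp(N^C-\mathsf LN^{-C}).
\]
We have to show that $\varepsilon\ge e^{-N^C}$, and we may assume $\varepsilon\le1$.

There are $\lfloor N/2\rfloor$ rectangles $S_k$ between $\Lambda$ and $\Lambda^*$, and the
mass of $\psi$ grows over all of them by a factor at most $N^C$. So each point of
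$\mathcal Z$ has a $k$ with
\begin{equation}\label{flat}
\|\psi\|^2_{S_{k+1}\setminus S_k}\le CN^{-1}\log N\,\|\psi\|^2_{S_k}.
\end{equation}
The flux of the constant vector $\chi_\Lambda$ through $\mathcal Z$ is at least
$|\mathcal U|/2$. Fix $k$ such that the part $\mathcal Z_k$ where (\ref{flat}) holds
carries flux at least $|\mathcal U|/N$. Put $S=S_k^{(1)}$. The normal has nonnegative
entries, so the flux of $\chi_S$ through $\mathcal Z_k$ is at least as large. Define
\[
\alpha(z,s)=\alpha+\chi_S\,\big(z^2\alpha+z\sqrt N\,W+s\big).
\]
Let $r=N^{-C}$ be much smaller than $\varrho$. For real $|z|\le r$, let $n(\alpha,z)$ count
the $s\in[-r,r]$ with $\alpha(z,s)\in\mathcal Z_k$. The Jacobian of
$\alpha\mapsto\alpha(z,0)$ is at most $2$, so $\int n\,d\alpha\ge r|\mathcal U|/N$. The
integrand vanishes outside the $Nr$-neighbourhood of $\mathcal U+[-1,1]\chi_\Lambda$, whose
volume is at most $N^C|\mathcal U|$. Therefore we can fix $\alpha$ such that
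\begin{equation}\label{length}
\int_{-r}^rn(\alpha,z)\,dz\ge N^{-C}.
\end{equation}
Here we count only points at which the real zero set is an analytic hypersurface with the
normal described above. Through each of them passes a real analytic branch $s(z)$ of the
curve $d(\alpha(z,s))=0$. By (\ref{flat}) its slope satisfies $|s'|\le1$.

\emph{Step 4: the curve near $z=-i$.} At $z=-i$ the potential on $S$ equals
$s-i\sqrt N\,W$. Let $|z+i|=N^{-C_*}$ with $C_*$ large, and let $|s|\le2\log^2N$. Let
$\cK_e$ be obtained from $\cK$ by adding $-i\sqrt N\chi_{S_k}$ to $t$, and put
$A_e=\cK_e^{-1}A$. By (\ref{pass}), $\|\chi_SA_e\chi_S\|\le1$ and
$\|\cK_e^{-1}\|\le N^C$. Moreover
\[
\cK=\cK_e\,(1+i\sqrt N\,A_e\chi_{S_k}).
\]
In $\Lambda^*$ we have $(-\Delta+\alpha^r-E)A=1-\Gamma\Im G^r$. So for a unit vector $f$
supported in $S_k$, the function $A_ef$ solves
\[
\big(-\Delta-i\sqrt N(W+\chi_{S_k})+s-E\big)\psi=f
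\]
in $S$, up to an error $N^C(N^{-C_*}+N^{-C_1})$. Compare it with the solution of the same
equation in $\R^2$. By Agmon's estimate across the layer $S\setminus S_k$, the two differ
on $S_k$ by at most this error plus $\exp(-cN^{1/4})$.

We take $C_1\ge C_*$. Lemma \ref{model} and the operator form of Rouch\'e's theorem
\cite{GS} now show that each zero $s$ of $d$ is simple, and is the only zero inside a
circle on which $\|\cK^{-1}\|\le N^C$. There are at most $N^C$ zeros. By Lemma \ref{det}
and the minimum modulus principle, at each of them
\begin{equation}\label{test}
|\partial_sd|\ge e^{-N^C}.
\end{equation}

\emph{Step 5: Green's formula on the curve.} Let $z$ lie in the half-disc $|z|<2$,
$\Im z<0$. By (\ref{pass}) there is no zero for which $\Im t<0$ on all of $S$. Hence, for a
suitable constant $C'$, every zero satisfies $\Im\tilde s\ge|\Im z|$, where
$\tilde s=s-C'z$. Let $\Sigma$ be the normalization of the part of the curve on which $z$
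lies in this half-disc and $|\tilde s|<\log^2N$.

Let $h_1(z)$ equal $1$ for $|z+i|\le N^{-C_*}$, vanish on the boundary of the half-disc,
and be harmonic in between. Its inward normal derivative on $[-1,1]$ is at least
$c/\log N$. Let $h_2(\tilde s)$ be the harmonic measure of the circular arc in the upper
half-disc of radius $\log^2N$. Near the origin $h_2\le C\Im\tilde s/\log^2N$.

For $\epsilon>0$ the function $w=(h_1-h_2-\epsilon)_+$ has compact support in $\Sigma$. Its
Laplacian is at least $m_\epsilon-m$. Here $m_\epsilon\ge0$ is the flux measure on the
level line $h_1-h_2=\epsilon$, and $m$ is the pull-back of $-\Delta h_1$. The function
$u=\log(|\partial_sd|+\varepsilon)-N^C$ is subharmonic and nonpositive. Therefore
$\int u\,\Delta w\ge0$, and (\ref{test}) gives
\[
\int|u|\,dm_\epsilon\le\int|u|\,dm\le N^C .
\]
On the real branches of Step 3, $h_1-h_2$ vanishes and has inward normal derivative at
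least $c/\log N$. At the points counted in (\ref{length}) we have
$|u|\ge\log(1/\varepsilon)$. Letting $\epsilon\to0$, we obtain
$N^{-C}\log(1/\varepsilon)\le N^C$. This proves (\ref{disc}).
\end{proof}

As a consequence, a weak channel can be reduced at almost no cost, provided that the
absorption around it is comparable.

\begin{corollary}\label{weak}
Let $B\supset B(y,\ell)$ be a square and let $\tau\le\exp(-2N^{C_1})$. Suppose that
$\Gamma\ge\tau$ on $C_y\cup\partial B$ and $2\Gamma\le N^{-C_1}$ on $B(y,N^3)$. Suppose
that the couplings in $B(y,N^3)\cup\partial B$ have a joint density
$\Phi\le2\prod_j\varphi(\alpha_j)$ such that
\begin{equation}\label{smooth}
|\Phi(\alpha+h\chi_y)-\Phi(\alpha)|\le\varphi_h(\alpha_y)\prod_{j\ne y}\varphi(\alpha_j),
\qquad \|\varphi_h\|_{L^1}\le C|h|^\nu .
\end{equation}
If the channel $\lambda\chi_y$ with label $y$ is added, then
\[
\E\,\partial_\lambda\cQ\big|_{\lambda=0}\ge-e^{-N/2}\,\cV(B)/\tau .
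\]
\end{corollary}

\begin{proof}
Write $\cV=\cV(B)$. Lemma \ref{box}(a) gives $M_y(C_y)\le R^CZ\cV/(\tau+\lambda)$. Here
$Z\le2/\tau$, and the average of $Z$ over the couplings in $\partial B$ is at most $R^C$.
Mollify $\Phi$ in the variable $\alpha_y$ at scale $\sqrt\tau$, and let $I(\lambda)$ be the
mean of $\cQ$ for the new density. By (\ref{smooth}) and Lemma \ref{super}, $I'(0)$ differs
from the quantity in question by at most $R^C\tau^{\nu/2}\cV/\tau$.

Put $\lambda_1=\tau e^N$ and $T=e^{-2N}/\tau$. Then
$|I'(\lambda_1)|\le R^Ce^{-N}\cV/\tau$. For $\lambda\le\lambda_1$ write
$\partial_\lambda^2=\Delta-\partial_t^2$ and integrate the last term by parts once. Lemma
\ref{super}, the bound $s_2(G_{C_y})\le1/\tau$ and Theorem \ref{minami} give
\[
I''(\lambda)\le\frac{R^C\cV}{\tau}
\Big(T+\frac{e^{-4N}}{T\tau^2}+\frac1{\sqrt\tau}\Big)
\le\frac{R^Ce^{-N}\cV}{\tau\lambda_1}.
\]
Integration over $[0,\lambda_1]$ completes the proof.
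\end{proof}

\section{Bound States in the Continuum as Ports}

\begin{lemma}\label{bic}
There are $\sigma>0$ and couplings $b_j$ in a compact subset of $J$ such that
$H_b=-\Delta+\sum_jb_j\chi_j$ has a real normalized eigenfunction $v$ with eigenvalue $E$
and $\|v\|_{C_j}\asymp e^{-\sigma|j|_1}$. Moreover, for $I=[E-R^{-9},E+R^{-9}]$,
\begin{equation}\label{nontrap}
\big\|\big(\mathbf 1_I(H_b)-\langle v,\cdot\rangle v\big)\chi_{B(0,3R)}\big\|\le1/4 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $k=\pi m/n\notin\frac\pi2\Z$, where $n$ is an integer and $m$ is a power of two,
such that $E-2k^2\in J$. Let $p(x)=\sin(2kj)$ for $|x-j|<1/2$, $j\in\Z$. This function is
odd and $n$-periodic. Its Fourier coefficient at frequency $2k$ has modulus
$|\sin k|/(2k)\ne0$.

We use standard Floquet theory \cite{Ea} for $-d^2/dx^2+\epsilon p$ with a small fixed
$\epsilon$. The $m$-th gap has the edges $k^2\pm c|\epsilon|+O(\epsilon^2)$. Since $p$ is
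odd, the $m$-th Dirichlet eigenvalue on $[0,n]$ is $\lambda=k^2+O(\epsilon^2)$, and so it
lies inside the gap. The corresponding solution is a Floquet solution. After changing the
sign of $\epsilon$ if necessary, it decays at $+\infty$. Its odd extension $\psi$ is an
eigenfunction of $h=-d^2/dx^2+\epsilon p(|x|)$. We take
\[
H_b=h\otimes1+1\otimes h+E-2\lambda,\qquad v=\psi\otimes\psi .
\]

The eigenvalues of $h$ lie within $O(\epsilon)$ of the numbers $(\pi m'/n)^2$, $m'\ge0$.
Each gap contains at most one of each parity, and these are distinct. Since $m$ is a power
of two, $m'^2+m''^2=2m^2$ forces $m'=m''=m$. So no other pair of eigenvalues has the sum
$2\lambda$.

The operator $h$ is the direct sum of two periodic operators on the half-line. Their
spectral densities have at most inverse square root singularities, and on the bands the
solutions grow at most linearly. Hence, in a bounded range of energies, the measure
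$I'\mapsto\tr(\mathbf 1_{[-4R,4R]}\mathbf 1_{I'}(h))$ has mass $O(R)$, and its continuous
part is at most $CR^3|I'|^{1/2}$. Convolving this measure with itself, we bound the
squared Hilbert--Schmidt norm of the operator in (\ref{nontrap}) by $CR^4|I|^{1/2}$.
\end{proof}

We now fix $C_0=4C_1+4$ and put
\[
g=e^{-2\sigma R},\quad \gamma=g\,e^{\log^2R},\quad i_0=\lceil\sqrt R\rceil,\quad
\delta=2^{-i_0},\quad N_0=\lfloor R^{1/(3C_1)}\rfloor .
\]
The \emph{zone} at $x$ is the diamond $P$ of cells with $|j-x|_1\le R$. The cells with
$R<|j-x|_1\le R+10N_0^3$ form the \emph{gap}. Let $\xi_j$ be independent, with a fixed
smooth density supported in $[-1,1]$. An \emph{open port} at $x$ consists of
\begin{itemize}
\item the couplings $\alpha_j=b_{j-x}+g^2\xi_j$ in the zone;
\item the channel $\gamma\chi_P$, with label $x$;
\item the \emph{halo}, whose $i$-th layer, $i_0\le i\le3\ell$, consists of the channels
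$2^{-i}\chi_j$ with labels $j$, for all cells of $B(x,i\ell)$ outside the zone and the gap.
\end{itemize}
A \emph{closed port} has no channels and has the couplings $b_{j-x}+g^2\xi_j+t$. The shift
$t$ is independent of the $\xi_j$. Its law is the harmonic measure of the half-disc
$|z|<g^{3/4}$, $\Im z<0$, seen from $-i\gamma$, with the mass of the circular arc moved to
the point $g^{3/4}$.

Wherever a port is placed, the other channels will have total strength at most $g^2$ in
$B(x,\ell^3)$. We translate $v$ to $x$. Let $P'=P^{(1)}\setminus P$, and let $\zeta$ be a
smooth cutoff which equals one on $P$ and falls to zero in the middle of $P'$.

\begin{lemma}\label{zone}
In an open port, replace the term $-i\gamma\chi_P$ by $z\chi_P$, where $|z|\le g^{3/4}$ and
$\Im z\le0$. Let $L\psi=f$, $\beta=\langle v,\zeta\psi\rangle$ and
$\mu=\|\psi\|_{P'}+\|f\|_{P\cup P'}$. Then
\begin{equation}\label{z1}
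\|\zeta\psi-\beta v\|+\sqrt g\,|\beta|\le R^C\mu,\qquad
|z\beta-\langle\zeta v,f\rangle|\le R^C\sqrt g\,\mu .
\end{equation}
If $\mathcal H$ is the part of $B(x,3R)$ outside the zone and the gap, then
\begin{equation}\label{z2}
\|\psi\|_{\rm gap}\le\delta^{-1}(\|\psi\|_{\mathcal H}+\|f\|_{B(x,3R)}),\qquad
s_2(G_P)\le\delta^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
Regard $\psi^\perp=\zeta\psi-\beta v$ as a function on $\R^2$. Outside $P\cup P'$ it equals
$-\beta v$. So $\sqrt g|\beta|\le C\|\psi^\perp\|$, and the norm of $\psi^\perp$ outside
$B(x,3R)$ is at most $\|\psi^\perp\|/4$. By (\ref{nontrap}),
\[
\tfrac12R^{-9}\|\psi^\perp\|\le\|(H_b-E)\zeta\psi\|\le C\mu+2g^{3/4}\|\zeta\psi\|
\le C\mu+Cg^{1/4}\|\psi^\perp\|.
\]
This proves the first inequality of (\ref{z1}). Next, $L\zeta v-z\zeta v$ has norm $O(g^2)$
on $P$ and $O(R\sqrt g)$ on $P'$. Pairing it with $\psi$ gives the second.

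Suppose that $\|\psi\|_{\rm gap}=1$ and
$\|\psi\|_{\mathcal H}+\|f\|_{B(x,3R)}\le\delta$. By (\ref{z1}), the norm of $\psi$ within
distance $O(N_0^3)$ of the gap is at most $\exp(CN_0^3)$. Apply (\ref{three}) around the
gap cell where $\psi$ is largest, with $r=30N_0^3$ and $\mathbb D'\subset\mathcal H$. This
gives $R^{-C}\le\exp(CN_0^4)\,\delta^\vartheta$, which is false.

Finally let $f$ be supported in $P$ and impose the single condition $\beta=0$. Then
$\|\psi\|_P\le R^C\delta^{-1}(\|\psi\|_{\mathcal H}+\|f\|)$, while (\ref{ward}) gives
$\delta\|\psi\|_{\mathcal H}^2\le\|f\|\|\psi\|_P$. Hence
$\|\psi\|_P\le R^C\delta^{-3}\|f\|$.
\end{proof}

\begin{theorem}\label{close}
Let $B=B(x,\ell^3)$, and let the couplings in $B\setminus P$ be i.i.d. with density
$\varphi$. Fix everything outside $B$. The expectations with an open and with a closed port
at $x$ satisfy
\[
\E^{\rm c}\cQ\le\E^{\rm o}\cQ+e^{-N_0/3}\,\cV(B).
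\]
\end{theorem}

\begin{proof}
First we keep the halo. Let $e(z)$ be the mean of $\cQ$ in the situation of Lemma
\ref{zone}, with $z=t-i\lambda$. By Lemmas \ref{super}, \ref{box}(a) and \ref{zone},
\[
|\nabla e|\le\frac{R^C\cV(B)}{\lambda+\eta},\qquad
\Delta e\le\frac{\delta^{-5}\cV(B)}{\lambda+\eta}.
\]
Thus $e+\delta^{-5}\cV(B)(\lambda+\eta)\log\frac1{\lambda+\eta}$ is superharmonic in the
half-disc. The added term is nonnegative. The arc has harmonic measure
$O(\gamma g^{-3/4})$, and $e$ varies along it by at most $R^C\cV(B)$. Therefore the mean of
$e(t)$ over the law of the shift is at most $e(-i\gamma)+g^{1/5}\cV(B)$.

Now we switch off the layers of the halo in the order $i=i_0,i_0+1,\dots$ While layer $i$
is being reduced, $\Gamma\ge\tau=\max(\eta,2^{-i-1})$ on $B_i=B(x,(i+1)\ell)$, outside the
zone and the gap. For the last layer this holds because $2^{-3\ell}<\eta$. If $y$ belongs
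to the layer, then $B(y,N_0^3)$ does not meet the zone. So Corollary \ref{weak} applies
with $N=N_0$. Removing the layer increases the mean of $\cQ$ by at most
$R^Ce^{-N_0/2}\E\cV(B_i)$. Lemma \ref{box}(b) completes the proof.
\end{proof}

\section{Coupling of the Ports to the Medium}

The error in Theorem \ref{close} has to be compared with the contribution of an open port
to $\cQ$. So we must show that waves in the medium cannot avoid the ports. The first step
is that a local change of the couplings scatters any solution into any other. Put
$D=\lceil\log^2R\rceil$.

\begin{lemma}\label{scatter}
Let $S=B(x_0,2D)$ and $S'=B(x_0,20D)$. Let $u=Gf$ and $w=Gf'$, where $f$ and $f'$ vanish on
$S'$. Suppose that
\[
\|G_{S'}\|+\|u\|_{S'}+\|w\|_{S'}+|\langle f',Gf\rangle|\le R^C,\qquad
\min(\|u\|_S,\|w\|_S)\ge e^{-CD^{4/3}}.
\]
If the couplings in $S$ are resampled with the density $\varphi$, then the new amplitude
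satisfies $|\langle f',Gf\rangle|\ge1/K$ with probability at least $1/K$.
\end{lemma}

\begin{proof}
Add to $L$ a complex step function $t$ supported in $S$, and mark the new objects by a
subscript $t$. The amplitude $F(t)=\langle f',G_tf\rangle$ satisfies
\[
F(t)=F(0)-\langle w,t(1+G_St)^{-1}u\rangle,\qquad
\partial F/\partial t_j=-\int_{C_j}u_tw_t .
\]
We first find a complex $t$ at which $F$ is not small. All discs $\mathbb D_r$ are centred
at $x_0$.

Choose $t_0$ so that $L+t_0$ equals $-\Delta$ on $B(x_0,D)$ and $-\Delta-i$ on the rest of
$S$. By (\ref{ward}) and the Poincar\'e inequality, $\|\chi_SG_{t_0}\chi_S\|\le D^C$. By
the resolvent identity, $u_{t_0}$ and $w_{t_0}$ obey bounds of the same form as $u$ and
$w$. By (\ref{three}), their maxima on $\mathbb D_{D/4}$ are at least $e^{-CD^{4/3}}$. So
there is $r\in[D/4,D/2]$ such that both maxima grow by a factor at most $e^{CD^{1/3}}$ from
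$\mathbb D_r$ to $\mathbb D_{r+5}$. For the moment normalize both maxima on
$\mathbb D_{r+5}$ to be one.

Let the cell $C_j$ contain a point of $\partial\mathbb D_r$ where $|u_{t_0}|$ is largest.
Then $\|u_{t_0}\|_{C_j}\ge e^{-CD^{1/3}}$. The function $e=G_{t_0}\chi_ju_{t_0}$ solves
$-\Delta e=\chi_ju_{t_0}$ in $\mathbb D_D$, and $\|e\|_S\le D^C$. Since
$\overline{u_{t_0}}$ is harmonic, Green's formula gives
\[
\|u_{t_0}\|_{C_j}^2\le C\sup_{2\le|x-j|\le3}|e| .
\]
Put $\epsilon=\sup_{\mathbb D_{D/100}}|e|$. A bounded chain of three-circle inequalities
for harmonic functions gives $|e|\le D^C\epsilon^c$ for $D/20\le|x-j|\le D/5$. Expand $e$
in circular harmonics about $j$. Use this bound for the growing terms and for the decaying
terms of order at most $n$. Use the bound $D^C$ on $|x-j|=1$ for the other terms. We obtain
$|e|\le D^C(\epsilon^cD^n+2^{-n})$ for $2\le|x-j|\le3$. With $n=CD^{1/3}$ this shows
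$\epsilon\ge\exp(-CD^{1/3}\log D)$. Choose $j'$ in the same way for $w$.

Let $\epsilon_0=\exp(-D^{2/5})$ and $t_1=t_0+\epsilon_0(m\chi_j+m'\chi_{j'})$ with
$m,m'\in\{0,1,2\}$. Up to $O(D^C\epsilon_0^2)$, the function $u_{t_1}$ is affine in
$(m,m')$, and the coefficient of $m$ is $-\epsilon_0e$. So its maximum on
$\mathbb D_{D/100}$ is less than $\epsilon_0^2$ for at most three of the nine pairs. The
same holds for $w_{t_1}$. Fix a pair which is good for both.

Both functions are harmonic and bounded by $2$ in $\mathbb D_{D/5}$. Apply Cartan's lemma
on the line through their maximum points in $\mathbb D_{D/100}$. It gives a point of
$\mathbb D_{D/50}$ where $|u_{t_1}w_{t_1}|\ge\epsilon_0^C$. Hence on
$B(x_0,\lceil D/50\rceil)$ the product agrees, up to a tenth of its maximum, with its
Taylor polynomial of degree $n=CD^{2/5}$. By Markov's inequality this polynomial varies
over a cell by at most $Cn^2/D=o(1)$ times its maximum. So the integral of
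$u_{t_1}w_{t_1}$ over some cell has modulus at least $\epsilon_0^C$. We undo the
normalization and apply Cauchy's estimate. This gives a point $t_2$ within $D^{-C}$ of
$t_1$ with
\[
|F(t_2)|\ge e^{-CD^{4/3}},\qquad \|(1+G_St_2)^{-1}\|\le D^C .
\]

It remains to return to admissible real couplings. By (\ref{rank1}), Lemma \ref{det} applies
to $G_S$ with a small fixed $\epsilon$ and $n=CD^2$. Thus $d$ and the product
$\Psi=d\cdot F$ are analytic and bounded by $e^{D^4}$ for $\|t\|_\infty\le1/(2\epsilon)$,
and $|\Psi(t_2)|\ge e^{-D^4}$. Let $\mathcal J$ be the real cube of those $t$ which put all
couplings of $S$ into $J$. A polynomial of total degree $m$ has modulus at $t_2$ at most
$C^m$ times its supremum on $\mathcal J$, with $C$ independent of the dimension. This is
the Bernstein--Walsh inequality for a product of intervals \cite{Kl}. Applied to the Taylor
polynomial of $\Psi$ it gives
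\[
e^{-D^4}\le C^m\Big(\sup_{\mathcal J}|\Psi|+e^{D^4}(C\epsilon)^m\Big).
\]
With $m=D^5$ and $\epsilon$ small we get $\sup_{\mathcal J}|\Psi|\ge e^{-CD^5}$. By
Cauchy's estimate, $|F|\ge e^{-CD^5}$ on a subcube of $\mathcal J$ of side $e^{-CD^5}$.
This subcube has probability at least $e^{-CD^7}$.
\end{proof}

To \emph{insert} an open port at $y$ means to add its channels, to draw its couplings in
$P$, and to resample with the density $\varphi$ the other couplings in the diamond $P^+$ of
radius $R+10$. Let $\E_S$ be the expectation for this operation followed by the resampling
of a square $S\subset B(y,3R)\setminus P^+$.

\begin{theorem}\label{bright}
Let $B=B(y,4\ell^2)$ and $u=Gf$, where $f=0$ on $B$. Suppose that $\|G_B\|\le R^C$ and
$\|u\|_B\le R^C\|u\|_{C_y}$. Then the new inverse $G'$ satisfies
\[
\|u\|_{C_y}^2\le K\sum_S\E_S\big[\gamma\|G'f\|_P^2\big].
\]
\end{theorem}

\begin{proof}
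Since $\delta R^C$ is small, the hypotheses persist when the halo is added. So we include
the halo in $G$, and we normalize $\|u\|_{C_y}=1$. The rest of the insertion takes place in
$P^+$. Put $O=B(y,3R)\setminus P$. By Lemma \ref{wegner}(ii),
$\|G'_{P^+\setminus P}\|\le R^C$ with probability at least $1/2$. We restrict ourselves to
this event. Formula (\ref{ring}) for $P^+$ bounds $\chi_{P^+\setminus P}G'\chi_O$.
Transposing and using (\ref{ring}) again, we get $\|G'_O\|\le R^C$. For $u'=G'f$, formula
(\ref{ring}) in the two directions gives
\[
\|u'\|_O\le R^C,\qquad \|u'\|_{\partial P^+}\ge R^{-C}.
\]

Put $f'=\gamma g^{-1/2}\chi_yv$ and $w=G'f'$. Let $\psi$ be $u'$, or the image under $G'$
of a unit vector supported in $O$. Then (\ref{z1}) with $z=-i\gamma$ gives
$\gamma|\beta|\le R^C\sqrt g$, and therefore $|\langle f',\psi\rangle|\le R^C$. By symmetry
$\|w\|_O\le R^C$. Now apply (\ref{z1}) to $w$. Since $\gamma/g$ exceeds every power of $R$,
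we find
\[
\zeta w=\beta v+O(R^C),\qquad |\beta|\asymp g^{-1/2}.
\]
So $w$ has norm at least one on every cell with $|j-y|_1=R-D$. Within distance $O(D)$ of
$\partial P^+$, both $u'$ and $w$ have norm at most $e^{CD}$.

Take a cell of $\partial P^+$ on which $u'$ has norm at least $R^{-C}$. Choose $x_0$ within
distance $100D$ of it such that $B(x_0,20D)$ misses $P^+$. By (\ref{three}), the hypotheses
of Lemma \ref{scatter} hold for $u'$ and $w$. The theorem follows, because
$\gamma\|G'f\|_P^2\ge(g/\gamma)|\langle f',G'f\rangle|^2$.
\end{proof}

\section{The Dirichlet Bound and the Spectrum}

Fix $\kappa\in\{0,1\}$. From now on each cell carries the \emph{background} channel
\begin{equation}\label{back}
\Gamma_j=(\eta+\kappa e^{-|j|})\chi_j
\end{equation}
with label $j$. When $\kappa=1$, the second term serves as a source of flux.

\begin{theorem}\label{dirichlet}
Let $\cQ$ be the form of the operator (\ref{H}) in $L^2(\R^2)$ with the channels
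(\ref{back}). For every $E>0$ and $\epsilon>0$ there is a constant $C$ such that
\[
\E\cQ\le C\cD+\epsilon\kappa\|\theta\|_\infty^2
\]
for all $\eta\in(0,1]$ and all finitely supported $\theta$.
\end{theorem}

For the proof we remain on the torus and introduce an ensemble with sparse ports. A
\emph{generation} is specified by a small number $q$. Its parameters are
$R=\lfloor(\log1/q)^{1/4}\rfloor$ and $p=q^{1/4}$, together with those of Section 5. At
most two generations are present at a time, $q$ and $q'=qe^{-N_0/6}$. Their values of $R$
differ by at most one, and in estimates we use the parameters of $q$. For both we shall
always have
\begin{equation}\label{range}
e^{-2\ell}\le\eta\le q^{1/3}.
\end{equation}

Each site is, independently, a \emph{candidate} of generation $q$ with probability
$\varpi\le q^{3/4}$, and likewise for $q'$. We call the generation \emph{full} if equality
holds. A candidate $x$ is \emph{active} if there is no other candidate within distance
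$\ell^4$ and if, in the case $\kappa=1$, $|x|\ge\ell^4$. (Here $\ell$ refers to its own
generation.) Let $\Phi_0$ be the product density of the couplings in its zone, and let
$\Phi_{\rm c}$ be their density for a closed port. The latter is supported where all
couplings lie in $J$, and its $C^1$ norm is at most $e^{CR^3}$. Hence
\begin{equation}\label{dominate}
p\,(\Phi_{\rm c}+|\nabla\Phi_{\rm c}|)\le\Phi_0/2 .
\end{equation}
With probability $p$ an active candidate becomes an open port. Otherwise it has no
channels, and its zone receives the density $(\Phi_0-p\Phi_{\rm c})/(1-p)$. All remaining
couplings are i.i.d. with density $\varphi$.

Thus an active candidate changes an expectation by $p(\E^{\rm o}-\E^{\rm c})$. Given the
candidates and the open ports, each coupling has a conditional density bounded by $e^{CR}$.
Outside the open zones the bound is a constant. Put
\[
X=\E\cQ,\qquad \cM=\sum_y\E\cV(C_y),\qquad U=\cD+\kappa\|\theta\|^2_\infty .
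\]

Let $\cN_x$ be the event that $B(x,2\ell^5)$ contains no candidate, and let
$B_x^*=B(x,\ell^6)$. The data outside $B_x^*$ are independent of the candidates in
$B(x,2\ell^5)$. For $r\le\ell^5$, Lemma \ref{box}(c), (b), and (c) again on $\cN_x$, give
in turn
\begin{equation}\label{comp}
\begin{gathered}
\sum_x\E\cV(B_x^*)\le e^{CR}\cM,\qquad
\sum_x\E\big[\mathbf 1_{\cN_x^c}\cV(B(x,r))\big]\le e^{CR}q^{3/4}\cM,\\
\sum_x\E\cV(B(x,r))\le R^C\cM .
\end{gathered}
\end{equation}

\begin{lemma}\label{observe}
If the generation $q$ is full, then $q\cM\le K(X+qU)$. The same holds for $q'$.
\end{lemma}

\begin{proof}
If $\kappa=1$, the sites $x$ with $|x|\le3\ell^5$ contribute at most $R^CU$ to $\cM$, by
(\ref{cap}). We omit them. For the other sites put $B_j=B(x,j\ell^3)$ and $\cV_j=\cV(B_j)$,
$0\le j\le\ell^2$. Lemma \ref{box}(a) gives $\cV_0\le R^C\eta^{-1}\cV_{\ell^2}$. So there
is always a $j$ with $\cV_j\le2\cV_{j+1}$. This event does not depend on the couplings in
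$B_j$. By Lemma \ref{box}(b) and (\ref{comp}),
\begin{equation}\label{min}
\cM\le R^C\sum_{x,j}\E\big[\mathbf 1_{\cN_x}\min(\cV_j,\cV_{j+1})\big]+R^CU .
\end{equation}

Let $T$ be a large power of $R$. By Lemma \ref{wegner}(ii), the event
$\|G_{B_{j+1}}\|>T$ contributes at most $R^CT^{-1}\E\cV_{j+1}$ to the term $(x,j)$. On its
complement consider the functions
\[
u=(\theta_a-\theta_x)\,G\chi_{B_{j+1}^c}\Gamma_a^{1/2}e_k ,
\]
where $a$ runs through the channels and $e_k$ through an orthonormal basis. By
(\ref{ring2}),
\[
\cV_j\le C\sum_u\|u\|_{B_j}^2+R^C\cD_x,\qquad
\sum_u\|u\|_{B_{j+1}}^2\le CT^2\cV_{j+1}.
\]
Call a cell $C_y\subset B_j$ good for $u$ if $\|u\|_{B_{j+1}}\le T^2\|u\|_{C_y}$. The other
cells contribute at most $R^CT^{-2}\cV_{j+1}$. By (\ref{comp}) we can fix $T$ so that these
two errors are absorbed into the left side of (\ref{min}).

To a good pair $(u,y)$ we apply Theorem \ref{bright}. Summing over $u$, we bound the good
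terms at $y$ by $K\sum_S\E_S[\gamma M_x(P)]$, where $P$ is the zone at $y$. On $\cN_x$, the
operation $\E_S$ produces the conditional law of the ensemble given that $y$ is an open
port and the only candidate in $B(x,2\ell^5)$. That event has probability at least
$q\,\P(\cN_x)$. Hence
\[
\cM\le\frac Kq\sum_y\E\big[\mathbf 1_{y\ \rm open}\,\gamma M_y(P)\big]+KU .
\]
The sum on the right is at most $2X$.
\end{proof}

\begin{lemma}\label{deriv}
For either generation, with its own $\varpi$ and $p$,
\begin{equation}\label{d1}
|\partial_\varpi X|\le R^Cp\,\cM,\qquad \partial_\varpi X\ge-R^Ce^{-N_0/3}p\,\cM .
\end{equation}
If only the generation $q$ is present and $\eta\le e^{-\ell}$, then
\begin{equation}\label{d2}
\eta\,\partial_\eta X\ge-q^3(\cM+X+\cD).
\end{equation}
\end{lemma}

\begin{proof}
The derivative $\partial_\varpi X$ is the sum over $x$ of the mean effect of adding a
candidate at $x$. Suppose that there is another candidate in $B(x,2\ell^5)$. Then we
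compare both values of $\cQ$ with $\cQ^{B_x^*}$. By Lemma \ref{box}(d) and (\ref{comp}),
these cases contribute at most $e^{CR}q^{3/4}\cM$ in total, which is less than $p^2\cM$.
Otherwise the effect is zero or $p(\E^{\rm o}\cQ-\E^{\rm c}\cQ)$. Lemma \ref{box}(d),
Theorem \ref{close} and (\ref{comp}) give (\ref{d1}).

The derivative $\partial_\eta\cQ$ is the sum over $y$ of the derivatives considered in
Corollary \ref{weak}. Each of them is at least $-M_y(C_y)$. Put
$N=\lceil10\log1/q\rceil$, so that $\eta\le\exp(-2N^{C_1})$. We condition on the candidates
and on the open ports, and distinguish three classes of cells.

If $\kappa=1$, the cells with $|y|\le2N^3$ have $\Gamma_y\ge e^{-2N^3}$. So their
$M_y(C_y)$ sum to at most $2e^{2N^3}\cQ$.

For the cells within distance $3\ell$ of an open port, the sum is at most
$e^{CR}(\cQ+\cD)$. Outside the gap this holds because $\Gamma\ge\gamma$ there. In the gap
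we use (\ref{z2}) for the sources outside $B(x,3R)$. For the sources inside we use the
bound $\|G_{B(x,3R)}\|\le e^{CR}$, which follows from (\ref{z2}) and (\ref{ward}), together
with elliptic regularity.

For each remaining cell, Corollary \ref{weak} applies with $\tau=\eta$ and $B=B(y,\ell)$.
Indeed, $B$ meets at most one zone, this zone is not open, and (\ref{dominate}) implies the
hypotheses on $\Phi$. By (\ref{comp}) these cells contribute at least $-R^Cq^5\cM/\eta$.
Since $\eta e^{3N^3}\le q^3$, (\ref{d2}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
Fix a small $q_0$ and define $q_{n+1}=q_n'$. The corresponding $R_n$ and $N_{0,n}$ grow at
least like a power of $n$. Denote the value of $\eta$ in the theorem by $\eta_*$. If
$\eta_*\ge q_0$, the claim follows from the Combes--Thomas estimate
\begin{equation}\label{ct}
\|\chi_iG\chi_j\|_2\le C_\eta e^{-c\eta|i-j|}.
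\end{equation}
Otherwise put $\eta_n=\max(\eta_*,e^{-\ell_n})$. Let $X_n$ be the value of $X$ when
$\eta=\eta_n$ and the generation $q_n$ is full and alone. By (\ref{ct}), $X_0\le C\cD$ with
$C$ depending on $q_0$.

We pass from $X_n$ to $X_{n+1}$ in three stages. First we lower $\eta$ from $\eta_n$ to
$\eta_{n+1}$. Then we fill the generation $q'=q_{n+1}$. Then we empty the generation
$q=q_n$. In the first two stages Lemma \ref{observe} applies with $q$, and in the third
with $q'$. By Lemma \ref{deriv}, the quantity $\log(X+qU)$ increases in the three stages by
at most
\[
Kq^2,\qquad Kq'/q,\qquad Ke^{-N_0/3}q/q' .
\]
Each of these is at most $Ke^{-N_0/6}$, which is summable over $n$. If $q_0$ is small, we
conclude that $X_n\le2(X_0+q_0U)$.

We stop at the first $n$ with $q_n\le\eta_*^2$. Up to this point (\ref{range}) holds, and
now $\eta_n=\eta_*$. It remains to empty the last generation. By (\ref{ring2}),
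$\cV(C_y)\le CM_y(C_y)+\cD_y$, and therefore $\cM\le CX/\eta_*+R^C\cD$. By the first
inequality of (\ref{d1}), emptying the generation increases $\log(X+\cD)$ by at most
$R^Cq_n^{1/2}$.

The final ensemble is the original one, and it satisfies
$X\le C\cD+4q_0\kappa\|\theta\|_\infty^2$. No constant depends on the torus. For fixed
$\eta_*$ and $\theta$, the estimate (\ref{ct}) allows us to pass to $\R^2$.
\end{proof}

\begin{corollary}\label{kubo}
The bound (\ref{cond}) holds for every $E>0$.
\end{corollary}

\begin{proof}
Take $\kappa=0$ and $\theta_j=F(j/n)$, where $F\ne0$ is smooth, radial and compactly
supported. Then $\cD$ stays bounded as $n\to\infty$, and
$\sum_i(\theta_{i+j}-\theta_i)^2\to c|j|^2$ with $c>0$. Stationarity and Fatou's lemma give
the claim.
\end{proof}

\begin{theorem}\label{main}
Almost surely the operator (\ref{H}) has no absolutely continuous spectrum.
\end{theorem}

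\begin{proof}
Put $Y_0=\sum_je^{-|j|/2}\chi_j$ and $A(z)=Y_0(H-z)^{-1}Y_0$. For bounded intervals $I$ the
operator $Y_0\mathbf 1_I(H)$ is Hilbert--Schmidt. Therefore $A(E+i\eta)$ has a norm limit
$A$ as $\eta\downarrow0$ for almost every $E$ \cite[Section 6.1]{Ya}. Fix $E>0$ for which
this holds almost surely, and take $\kappa=1$. The resolvent identity gives
\[
GY_0=(H-E-i\eta)^{-1}Y_0\,\big(1-iA(E+i\eta)\big)^{-1},
\]
where the last factor has norm at most one. Hence $\eta\|\chi_SGY_0\|^2\to0$ for every
bounded set $S$, and
\[
\eta\,Y_0G^*GY_0\ \longrightarrow\ \mathcal T=(1+iA^*)^{-1}(\Im A)(1-iA)^{-1}.
\]

Fix $j$. Let $0\le\theta\le1$, $\theta_j=1$, and let $\theta$ vanish outside a bounded set
$S$. Then $\cQ\ge\eta\|\chi_{S^c}GY_0\chi_j\|^2$. By Fatou's lemma and Theorem
\ref{dirichlet},
\[
\E\|\chi_j\mathcal T\chi_j\|\le C\cD+\epsilon .
\]
For $\theta_i=(1-\log(1+|i-j|)/\log n)_+$ we have $\cD\le C/\log n$. Letting first
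$n\to\infty$ and then $\epsilon\to0$, we get $\chi_j\mathcal T\chi_j=0$ almost surely for
every $j$. Since $\mathcal T\ge0$, it follows that $\mathcal T=0$, and so $\Im A=0$.

By Fubini's theorem, almost surely $\Im A(E+i0)=0$ for almost every $E>0$. Also $H\ge0$.
Thus the spectral measure of every vector in the range of $Y_0$ is singular. This range is
dense, and the theorem follows.
\end{proof}

\end{document}
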